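\documentclass[11pt]{amsart}

\usepackage{amssymb}
\usepackage[british]{babel}

\theoremstyle{remark}
\newtheorem{rmk}{Remark}[section]
\newtheorem*{rmk*}{Remark}

\swapnumbers
\theoremstyle{plain}
\newtheorem{lemma}[rmk]{Lemma}
\newtheorem{prop}[rmk]{Proposition}
\newtheorem{thm}[rmk]{Theorem}
\newtheorem{cor}[rmk]{Corollary}

\theoremstyle{definition}
\newtheorem{defn}[rmk]{Definition}
\newtheorem{ex}[rmk]{Example}

\numberwithin{equation}{section}

\newcommand{\hodge}{{*}}
\newcommand{\G}{G_2}
\newcommand{\SU}{\operatorname{\textsl{SU}}(3)}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\D}{\mathcal D}
\newcommand{\ep}{\varepsilon}
\newcommand{\vol}{\mathrm{vol}}
\DeclareMathOperator{\adj}{adj}
\DeclareMathOperator{\inc}{inc}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Hess}{Hess}
\renewcommand{\geq}{\geqslant}
\renewcommand{\leq}{\leqslant}

\begin{document}
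\title[Compact $G_2$-manifolds from nilmanifolds]{Compact
$\boldsymbol{G_2}$-manifolds with small Betti numbers from half-integrable
nilmanifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
  Hitchin's flow turns half-integrable nilmanifolds with Lie algebra
  $(0,0,0,12,13,23)$ into incomplete metrics of holonomy~$\G$. It is shown
  that, after a free quotient of order four, a segment of the flow can be
  closed off at both ends. This gives a construction of compact manifolds with
  holonomy~$\G$ from arrangements of closed geodesics in a flat three-torus.
  Their Ricci-flat metrics collapse to an interval along six-dimensional
  infranilmanifolds. One of the manifolds is simply connected with $b_2=0$ and
  $b_3=7$.
\end{abstract}

\maketitle

\section{Introduction}
Compact seven-manifolds with holonomy $\G$ are the spaces on which M-theory
reduces to four dimensions with minimal supersymmetry, and they remain hard to
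find. The published examples come from resolving orbifolds \cite{Joyce,JK} or
from twisted connected sums and their variants \cite{Kovalev,CHNP,Nordstrom}.
Incomplete metrics are plentiful. An $\SU$-structure $(\omega,\psi^\pm)$ on
$N^6$ is called half-integrable, or half-flat, when $\psi^+$ and $\omega^2$ are
closed, and Hitchin's flow \cite{Hitchin} extends any real-analytic structure
of this kind to a torsion-free $\G$-structure. Chiossi \& Swann \cite{CS} found
the six nilpotent Lie algebras that carry a solution of
\begin{equation}
  \label{CSeq}
  d\psi^+=0,\qquad d\psi^-=\tfrac12\lambda\omega^2,\qquad \lambda\ne0.
\end{equation}
These are the half-integrable structures for which $N\times S^1$ has a
$\G$-connection with skew torsion and non-zero Lee form. They proposed the
study of the holonomy metrics having such structures on hypersurfaces.

In this paper we show that the simplest of the six algebras,
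$(0,0,0,12,13,23)$, leads to \emph{compact} manifolds with holonomy~$\G$. Its
flow produces the metric
\begin{equation}
  \label{wall}
  s^3ds^2+s^2\sum dx_i^2+s^{-1}\sum\theta_i^2,\qquad
  d\theta_i=dx_j\wedge dx_k,
\end{equation}
which has holonomy $\G$ and is singular at $s=0$. It is one of the domain walls
of Gibbons, L\"u, Pope \& Stelle \cite{GLPS}; related metrics occur in
\cite{AS,CF}. The question is raised in \cite{GLPS} whether such walls can be
resolved and joined to make a compact space that looks like an interval. For
the K3 surface this was achieved by Hein, Sun, Viaclovsky \& Zhang \cite{HSVZ},
and for Calabi-Yau manifolds of higher dimension by Sun \& Zhang \cite{SZ}.
Both works cap off the ends with solutions of the complex Monge-Amp\`ere
equation, a tool that is not available for~$\G$. Formal pictures of collapsing
$\G$-manifolds are discussed in~\cite{Li}, and collapse along circles is used
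in \cite{FHN} to build non-compact examples.

Our caps come from the three-torus symmetry of \eqref{wall}. Torsion-free
structures with such a symmetry were described by Madsen \& Swann \cite{MS}. In
\S\ref{sec:bundles} we loosen their ansatz so that it yields closed three- and
four-forms from a linear equation. The construction in \S\ref{sec:caps} lets
circles of the torus degenerate, in three independent directions, over skew
lines in a flat four-manifold. Transverse to a line we use the Taub-NUT and
Atiyah-Hitchin spaces. This device is taken from Foscolo's work on the K3
surface \cite{Foscolo}, and was anticipated in the physical literature
\cite{Sen,KM,GLPS}. The interaction between different lines produces torsion of
exactly the size at which Joyce's perturbation theorem \cite{Joyce} ceases to
apply. We therefore prove a borderline form of that theorem in
\S\ref{sec:small}, and remove most of the interaction by an approximation
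in~$L^2$.

In \S\ref{sec:compact} two caps are joined. The outcome,
Theorem~\ref{output}, is that any two arrangements of lines satisfying an
explicit arithmetic condition give a compact manifold with holonomy~$\G$. When
the lines are tilted with respect to the coordinate axes the cohomology is very
small. In particular, \emph{there is a compact simply connected manifold with
holonomy $\G$, $b_2=0$ and $b_3=7$}. For comparison, the one example in
\cite{Joyce} with $b_2=0$ has $b_3=215$, and twisted connected sums of Fano
threefolds of rank one have $b_3\geq71$ \cite{CHNP}. We know of no earlier
example with $b_2=0$ and so few moduli.

Finally, \S\ref{sec:limit} shows that the metrics collapse to an interval, and
that \eqref{wall} is, up to its singular end, a limit of local covers of compact
manifolds with holonomy~$\G$. This answers the question of \cite{GLPS} for the
wall \eqref{wall}, with cross-section a free $\Z_2^2$-quotient of the
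nilmanifold. The other five algebras of \cite{CS} are not treated here.

\section{$\G$-structures on torus bundles}
\label{sec:bundles}
\noindent Let $(t,x_1,x_2,x_3)$ be flat coordinates on a four-manifold, and
$\theta=(\theta_1,\theta_2,\theta_3)$ a connection on a principal three-torus
bundle over it. Throughout, $(i,j,k)$ is a cyclic permutation of $(1,2,3)$,
whilst other repeated indices are summed. Put
\begin{equation*}
  X_i=dx_j\wedge dx_k,\qquad \Theta_i=\theta_j\wedge\theta_k,\qquad
  \vol=dx_{123}\wedge dt.
\end{equation*}
Let $V,B$ be functions on the base with values in symmetric $3\times3$
matrices, and let $C$ be a real function. Write $V\!:\!B=\tr VB$ and
$D=(V\!:\!B-C)I-VB$, and define
\begin{equation}
  \label{forms}
  \begin{aligned}
    \varphi&=C\,dx_{123}-dx_a\wedge\Theta_a
      +B_{ab}\,\theta_b\wedge dx_a\wedge dt,\\
    \chi&=\theta_{123}\wedge dt-V_{ab}\,X_a\wedge\Theta_b
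      -D_{ab}\,\theta_b\wedge X_a\wedge dt.
  \end{aligned}
\end{equation}
Suppose for a moment that
\begin{equation}
  \label{exact}
  V>0,\qquad B=\adj V,\qquad C=\det V.
\end{equation}
Then $D=(\det V)I$, the form $\varphi$ is a $\G$-structure and
$\chi=\hodge\varphi$. To see this, rotate so that $V$ is diagonal and set
\begin{equation}
  \label{frame}
  e^{2i-1}=(V_jV_k)^{1/2}dx_i,\qquad e^{2i}=-V_i^{-1/2}\theta_i,\qquad
  e^7=(\det V)^{1/2}dt.
\end{equation}
With $\omega=e^{12}+e^{34}+e^{56}$ and
$\psi^++i\psi^-=(e^1+ie^2)(e^3+ie^4)(e^5+ie^6)$ one has
$\varphi=\omega\wedge e^7+\psi^+$ and $\chi=\psi^-\wedge e^7+\frac12\omega^2$.
Up to signs this is the ansatz of~\cite{MS}.

We now drop \eqref{exact} and consider the two-forms
\begin{equation}
  \label{curv}
  F_b=\partial_tV_{ab}\,X_a+E_{ab}\,dx_a\wedge dt,\qquad
  E_{ab}=\epsilon_{bcd}\,\partial_cB_{da}.
\end{equation}
Let $(\inc B)_{ab}=\epsilon_{acd}\epsilon_{bef}\partial_c\partial_eB_{df}$.
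This matrix is symmetric and divergence-free.

\begin{lemma}
  \label{closed}
  Suppose $\partial_aV_{ab}=0$. Then $F$ is closed if and only if
  $\partial_t^2V+\inc B=0$. If $d\theta=F$, then
  \begin{equation*}
    d\varphi=\beta_t\,\vol,\qquad d\chi=\beta_a\,\theta_a\wedge\vol,
  \end{equation*}
  where $\beta=\beta_t\,dt+\beta_a\,dx_a=B\!:\!dV-dC$.
\end{lemma}

\begin{proof}
  Differentiating \eqref{curv} gives
  $dF_b=(\partial_t^2V+\inc B)_{ab}X_a\wedge dt$. For the rest, note that
  $d\Theta_a=\epsilon_{abc}F_b\wedge\theta_c$ and $\tr E=0$. In $d\varphi$ the
  term in $\theta_c\wedge dx_{123}$ vanishes because $V$ is symmetric, and the
  coefficient of $\theta_c\wedge X_d\wedge dt$ is
  \begin{equation*}
    E_{cd}-(\tr E)\delta_{cd}-\epsilon_{dba}\partial_bB_{ac}=0.
  \end{equation*}
  What remains is $(B\!:\!\partial_tV-\partial_tC)\vol$. In $d\chi$ the terms
  containing $\Theta_b$ cancel, and the coefficient of $\theta_c\wedge\vol$ is
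  \begin{equation*}
    \partial_aD_{ac}-\epsilon_{bdc}V_{ab}E_{ad}
    =\partial_aD_{ac}-V\!:\!\partial_cB+\partial_a(VB)_{ac}
    =B\!:\!\partial_cV-\partial_cC.\qedhere
  \end{equation*}
\end{proof}

Under \eqref{exact} we have $\beta=0$, so the structure is torsion-free. Two
such solutions will be used.

\begin{ex}
  \label{GH}
  Let $n$ be a unit vector, $r$ the distance from a line parallel to~$n$, and
  $V=I+u\,nn^T$ with $u=k\nu/4\pi r$. Here $k\in\Z$, and $\nu$ is the period of
  the fibre circle in the direction~$n$. Rotating so that $n=(1,0,0)$, we find
  $d\theta_2=0=d\theta_3$ and $d\theta_1=\hodge_3du$ in the variables
  $(t,x_2,x_3)$. The structure is locally the product of a flat space, with
  coframe $dx_1,\theta_2,\theta_3$, and the hyperk\"ahler Gibbons-Hawking space
  of charge~$k$.

  For $k=1$ the latter completes to the Taub-NUT metric on~$\R^4$. For $k=-4$,
  divide it by the involution reversing $t,x_2,x_3$ and $\theta_1$. The result
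  is the asymptotic model of the complete Atiyah-Hitchin space, see \cite{AH}
  and \cite[\S3]{Foscolo}: outside a compact set the two hyperk\"ahler triples
  differ by $d\xi$, with $|\nabla^l\xi|=O(\nu^3r^{-2-l})$. The Atiyah-Hitchin
  space retracts onto $\R P^2$, and the cross-section of its end is $S^3/Q_8$.
  The kernel of the map $Q_8\to\Z_2$ of fundamental groups is generated by a
  loop whose lift joins a point to its image under the involution.
\end{ex}

\begin{ex}
  \label{nil}
  Let $V$ be diagonal and affine in~$t$. Then $d\theta_i=V_i'X_i$, so the level
  sets of $t$ are half-integrable nilmanifolds. For $V=tI$ the metric is
  \eqref{wall}. In the coframe \eqref{frame} its level sets have structure
  equations
  \begin{equation*}
    (0,\lambda e^{35},0,-\lambda e^{15},0,\lambda e^{13}),\qquad
    \lambda=-t^{-5/2}.
  \end{equation*}
  This is the solution of \eqref{CSeq} on $(0,0,0,12,13,23)$ given
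  in~\cite{CS}.
\end{ex}

For a symmetric divergence-free matrix $h$ one has
$\inc h=(\Delta_x\tr h)I-\Hess\tr h-\Delta_xh$, whilst
$\inc(fI)=(\Delta_xf)I-\Hess f$. Hence, with $\Delta=\partial_t^2+\Delta_x$,
\begin{equation}
  \label{linear}
  \partial_t^2h+\inc\bigl((\tr h)I-h\bigr)=\Delta h.
\end{equation}
We also record that, with $\sigma_2(h)=\tr\adj h$,
\begin{equation}
  \label{expand}
  \begin{gathered}
    \adj(I+h)=(1+\tr h)I-h+\adj h,\\
    \det(I+h)=1+\tr h+\sigma_2(h)+\det h.
  \end{gathered}
\end{equation}

\section{Closed structures with small torsion}
\label{sec:small}
\noindent Say that a $\G$-structure is \emph{$A$-bounded at scale $\ep$} if its
injectivity radius is at least $\ep/A$, and $\ep^l|\nabla^l\varphi|$ and
$\ep^{l+2}|\nabla^l\mathrm{Rm}|$ are at most $A$ for $l\leq3$. For a form $\eta$
put
\begin{equation*}
  \|\eta\|=\ep^{-7/2}\|\eta\|_{L^2}+\|\eta\|_{C^0}+\ep^{1/2}[\eta]_{1/2},
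\end{equation*}
the last term being the H\"older seminorm. Joyce's existence theorem
\cite[\S11.6]{Joyce} requires an error of order $\ep^{7/2+\alpha}$ in $L^2$ with
$\alpha>0$. We shall have no power of $\ep$ to spare, so we go through his
argument in the form needed.

\begin{prop}
  \label{perturb}
  For each $A$ there are $\delta_0,K>0$ with the following property. Let
  $\varphi$ be a closed $\G$-structure on a compact manifold, $A$-bounded at
  scale $\ep$, and let $\chi$ be a closed four-form with
  $\|\hodge\varphi-\chi\|\leq\delta\leq\delta_0$. Then there is a smooth exact
  form $\eta$ with $\|\eta\|\leq K\delta$ such that $\varphi+\eta$ is
  torsion-free.
\end{prop}

\begin{proof}
  Rescale so that $\ep=1$, and put $\psi=\hodge\varphi-\chi$. By
  \cite[\S10.3]{Joyce}, the four-form of $\tilde\varphi=\varphi+\eta$ is
  \begin{equation*}
    \tilde\hodge\tilde\varphi
    =(1+f)\hodge\varphi+\alpha\wedge\varphi-\hodge\eta-G(\eta).
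  \end{equation*}
  Here the function $f$ and the one-form $\alpha$ depend linearly and pointwise
  on $\eta$, and $G$ is a smooth equivariant map vanishing to second order
  at~$0$.

  Let $\Pi$ be the $L^2$-projection onto exact three-forms. Since $d\Pi\xi=0$
  and $d^*\Pi\xi=d^*\xi$, the interior Schauder estimate for $d+d^*$ bounds the
  $C^{0,1/2}$-norm of $\Pi\xi$ by a multiple of
  $\|\xi\|_{C^{0,1/2}}+\|\Pi\xi\|_{L^2}$. So $\Pi$ is bounded for $\|\cdot\|$
  by a constant depending only on~$A$. For small $\delta_0$, the map
  \begin{equation*}
    \eta\longmapsto\Pi\hodge\bigl((1+f)\psi-G(\eta)\bigr)
  \end{equation*}
  is therefore a contraction of a ball of radius $K\delta$. Its fixed point is
  exact and satisfies
  \begin{equation}
    \label{gauge}
    d\eta=0,\qquad d\bigl(\hodge\eta+G(\eta)-(1+f)\psi\bigr)=0.
  \end{equation}
  This system is a small perturbation of $d+d^*$, so $\eta$ is smooth by
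  elliptic regularity.

  From \eqref{gauge} we get
  $d\tilde\hodge\tilde\varphi=df\wedge\chi+d\alpha\wedge\varphi$. As
  $\tilde\varphi$ is closed, this five-form has no component of type $7$ with
  respect to $\tilde\varphi$ \cite{Bryant}. Taking types with respect to
  $\varphi$ instead,
  \begin{equation*}
    |df\wedge\hodge\varphi+(d\alpha)_7\wedge\varphi|
    \leq K'\delta\,(|df|+|d\alpha|).
  \end{equation*}
  The $L^2$-product of the two forms on the left is a fixed multiple of
  $\int df\wedge d\alpha\wedge\hodge\varphi=\int df\wedge d\alpha\wedge\psi$.
  Also $\int d\alpha\wedge d\alpha\wedge\varphi=0$ says that
  $\|d\alpha\|_{L^2}^2=3\|(d\alpha)_7\|_{L^2}^2$. It follows that
  $\|df\|_{L^2}^2+\|d\alpha\|_{L^2}^2$ is at most $K''\delta$ times itself. For
  small $\delta_0$ it vanishes, and so does $d\tilde\hodge\tilde\varphi$.
\end{proof}

\section{Capping off the nilmanifolds}
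\label{sec:caps}
\noindent Fix positive numbers $L_i,l_i$. The base will be $W=\R\times T$, where
$T=\R^3/\bigoplus L_i\Z$, and the fibre will be $\R^3/\bigoplus\ep l_i\Z$ with
$\ep$ small. Put $y_i=x_i/L_i$ and $\vartheta_i=\theta_i/\ep l_i$, so that these
have period one. The involutions
\begin{equation*}
  \rho_i\colon(t,y_i,y_j,y_k)\longmapsto(-t,y_i,-y_j,\tfrac12-y_k)
\end{equation*}
generate a group $\Gamma\cong\Z_2^3$. Each $\rho_i$ fixes four circles in
$\{t=0\}$. These twelve circles are disjoint, and we call them the \emph{axes}.
The remaining non-trivial elements have no fixed points. They are
\begin{gather*}
  \gamma_i=\rho_j\rho_k\colon(t,y_i,y_j,y_k)\longmapsto
  (t,y_i+\tfrac12,\tfrac12-y_j,-y_k),\\
  \tau=\rho_1\rho_2\rho_3\colon(t,y)\longmapsto
  \bigl(-t,y+(\tfrac12,\tfrac12,\tfrac12)\bigr).
\end{gather*}
The screw motions $\gamma_i$ generate a subgroup $\Gamma_0\cong\Z_2^2$. An
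element of $\Gamma$ has linear part $(\pm1,R)$ with $R$ a diagonal rotation. We
let it act on matrices by conjugation with $R$, and on the fibre torus by
$\pm R$. The formul{\ae} \eqref{forms} and \eqref{curv} are then equivariant.

A closed geodesic $\ell$ in a slice $\{t_\ell\}\times T$ has a primitive class
$m\in\Z^3$. We call $\ell$ a \emph{line} if there is a primitive $v\in\Z^3$ such
that $(v_il_i)$ is a positive multiple of $(m_iL_i)$. This notion depends only
on the ratios $L_i/l_i$ up to a common factor. Let $n_\ell$ be the unit
direction of $\ell$ and $\nu_\ell$ the length of the vector $(v_il_i)$. The axes
are lines.

\begin{defn}
  An \emph{arrangement} $\D$ is a finite $\Gamma$-invariant set of disjoint
  lines, which do not meet the axes, and whose projections to $T$ do not meet
  the screw axes of the~$\gamma_i$.
\end{defn}

The projection to the $(y_j,y_k)$-torus of a line preserved by $\rho_i$ or
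$\gamma_i$ contains a fixed point. So an orbit in $\D$ has either eight lines,
or four lines preserved by~$\tau$. The second case occurs when $t_\ell=0$ and
all $m_i$ are odd.

For $\ell\in\D$ choose a point $y$ on $\ell$, and put $w=y\times m$ and
$g_i=\gcd(m_j,m_k)$. With $(\!(z)\!)=z-\lfloor z\rfloor-\frac12$, define
\begin{equation}
  \label{pc}
  p_i(\D)=8-\tfrac12\sum_{\ell\in\D}v_im_i,\qquad
  c_i(\D)=\tfrac14\sum_{\ell\in\D}v_ig_i
  \Bigl(\!\!\Bigl(\frac{w_i-m_k/4}{g_i}\Bigr)\!\!\Bigr)\in\R/\Z,
\end{equation}
omitting terms with $g_i=0$ from the second sum.

Fix an arrangement $\D$ and a number $\delta>0$. Below, `the lines' are those of
$\D$, with charge $k_\ell=1$, together with the axes, with charge $k_\ell=-4$.
The distance from their union is denoted by~$r$. Constants called $K$ are
independent of both $\delta$ and~$\ep$. Those implicit in $O(\cdot)$ may depend
on~$\delta$, and pointwise $O$-estimates are meant to hold also after applying
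$\ep^l\nabla^l$.

\subsection*{The linear equation}
\noindent Let $u_\ell$ be the Green's function of $\ell$ in $W$, normalised so
that $u_\ell-\nu_\ell/4\pi r$ is smooth near $\ell$ and
\begin{equation*}
  u_\ell+\frac{\nu_\ell\,\mathrm{length}(\ell)}{2L_1L_2L_3}\,|t-t_\ell|
\end{equation*}
decays exponentially. It is constant in the direction $n_\ell$. Therefore
\begin{equation*}
  h_1=\sum_\ell k_\ell u_\ell\,n_\ell n_\ell^T
\end{equation*}
is harmonic off the lines, divergence-free and equivariant. By symmetry,
$h_1-|t|Q$ decays exponentially, where $Q$ is diagonal with entries
\begin{equation}
  \label{Q}
  Q_i=p_i(\D)\,l_i/L_jL_k.
\end{equation}

The singular part of $h_1$ along a line has rank one. So $\adj h_1$ and
$\det h_1$ are only $O(1/r)$, and are locally square-integrable. We can thus
choose a smooth equivariant symmetric matrix $S$, vanishing near the lines and
equal to $t^2\adj Q$ for large $|t|$, with
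\begin{equation}
  \label{approx}
  \|S-\adj h_1\|_{L^2(W)}\leq\delta.
\end{equation}
Now $\inc S$ has compact support and mean zero on each slice. Hence
$\Delta h_2=-\inc S$ has a unique exponentially decaying solution on~$W$. It is
smooth, symmetric, divergence-free and equivariant, with mean zero on each
slice. Choose a smooth even function $\zeta(t)$, vanishing near each $t_\ell$
and equal to $|t|^3\det Q$ for large $|t|$. Put $h=\ep h_1+\ep^2h_2$ and
\begin{equation}
  \label{VBC}
  \begin{gathered}
    V=I+h,\qquad B=(1+\tr h)I-h+\ep^2S,\\
    C=1+\tr h+\sigma_2(h)+\ep^3\zeta.
  \end{gathered}
\end{equation}
By \eqref{linear} and Lemma~\ref{closed}, the form $F$ is closed off the lines.

\subsection*{The bundle}
\noindent Since \eqref{curv} is linear,
$F=\ep\sum k_\ell F^\ell+\ep^2F'$. Here $F^\ell$ is the curvature that
Example~\ref{GH} associates to $u_\ell$. The form $F'$ is smooth on $W$ with no
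periods on a slice, so it has an equivariant primitive.

The period of $\ep F^\ell$ on a sphere linking $\ell$ is $\pm(\ep v_il_i)$.
After subtracting a constant combination of the $X_a$, it has no periods on the
slices $t<t_\ell$. It is then the curvature of a bundle $P_\ell$ with connection
over $W\setminus\ell$. We write the group law on torus bundles additively.
Choose one axis $o_i$ of each $\rho_i$ and one line from each orbit in~$\D$, and
put
\begin{equation}
  \label{P}
  P=\sum_{\gamma\in\Gamma}\gamma\Bigl(\sum\nolimits_8P_\ell-2\sum_iP_{o_i}\Bigr)
  +\sum_{\gamma\in\Gamma_0}\gamma\Bigl(\sum\nolimits_4P_\ell\Bigr)+P_0.
\end{equation}
The subscripts indicate the size of the orbit. The first sum has an evident
$\Gamma$-action, and the subtracted constants cancel in it because $\tau$
changes their sign.

The bundle $P_0$ is a correction for the orbits of four lines, which we now
treat one at a time and circle by circle. Write $P_\ell^i$ for the $i$th circle
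bundle of $P_\ell$, and let $\Gamma_i=\langle\rho_j,\rho_k\rangle$. This
subgroup acts trivially on the $i$th circle group, and it permutes the four
lines simply transitively. We use instead the decomposition
$\Gamma=\langle\gamma_i\rangle\times\langle\rho_j\rangle\times
\langle\tau\rangle$ only through the following statement, in which no choice of
$P_0$ need be made explicit.

\begin{lemma}
  \label{four}
  Let $\ell\in\D$ be preserved by $\tau$. The sum of $\ep F^{\ell'}$ over the
  orbit of $\ell$ is the curvature of a $\Gamma$-equivariant bundle, such that
  $\rho_j$ and $\rho_k$ act trivially on the $i$th circle over their axes.
\end{lemma}

\begin{proof}
  The circle bundle $U=\sum_{\gamma\in\Gamma_i}\gamma P^i_\ell$ is
  $\Gamma_i$-equivariant. As $\rho_j,\rho_k$ permute its summands freely, they
  act trivially on the fibres over their axes. Its curvature, normalised to
  have integer periods, is the required one plus the constant form
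  $-2v_im_i\,dy_j\wedge dy_k$. Take a circle bundle $U_0$ on the
  $(y_j,y_k)$-torus with curvature $v_im_i\,dy_j\wedge dy_k$. The constant forms
  in the summands $\gamma P^i_\ell$ are permuted by $\Gamma_i$ with signs, and
  $\rho_j$ reverses $dy_j\wedge dy_k$. So this constant, like those in
  $dy_k\wedge dy_i$ and $dy_i\wedge dy_j$, in fact cancels in the sum over
  $\Gamma_i$, and $U$ needs no correction by $U_0$.

  It remains to lift $\tau$, reversing the circle. The bundle $U+\tau^*U$ is
  the sum over $\Gamma_i$ of the translates of $P^i_\ell+\tau^*P^i_\ell$. The
  charges cancel in the latter, so it is a bundle on $W$ with constant
  curvature. The sum is flat and $\Gamma_i$-equivariant, with $\rho_j,\rho_k$
  acting trivially over their axes. The half-turns about those axes generate the
  whole orbifold fundamental group of $W/\Gamma_i$. So $U+\tau^*U$ is
  equivariantly trivial, and $\tau$ has a lift preserving the connection and
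  commuting with $\Gamma_i$. Its square is a constant rotation. That square is
  also the square of the lift of $\rho_i=\tau\gamma_i$, which reflects the
  circle over a fixed point. Hence it is trivial.
\end{proof}

From now on the last two terms of \eqref{P} stand for the sum of the bundles of
Lemma~\ref{four}. We add $\ep^2$ times an equivariant primitive of $F'$ to the
connection, and obtain a $\Gamma$-equivariant bundle $P$ with $d\theta=F$. Near
an axis of $\rho_i$, its $i$th circle has charge $-4$ and is reversed by
$\rho_i$. The other two circle bundles extend across the axis, and $\rho_i$ acts
trivially on their fibres there.

\subsection*{Closed forms}
\noindent From \eqref{VBC} we find
\begin{equation*}
  \beta=\ep^3(S\!:\!dh_1-d\zeta)+\ep^4S\!:\!dh_2.
\end{equation*}
Both summands are $\Gamma$-invariant, vanish near the lines and decay
exponentially. As $\Gamma$ fixes no constant one-form, their components have
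integral zero. The complement of thin tubes round the lines is connected, so
there are three-forms $\kappa_t,\kappa_a$ on $W$ with
\begin{equation*}
  d\kappa_t=\beta_t\,\vol,\qquad d\kappa_a=\beta_a\,\vol,
\end{equation*}
which vanish near the lines and are $O(\ep^3e^{-c|t|})$ for some $c>0$. After
averaging over~$\Gamma$, the forms
\begin{equation*}
  \varphi_1=\varphi-\kappa_t,\qquad \chi_1=\chi+\theta_a\wedge\kappa_a
\end{equation*}
are invariant. They are closed by Lemma~\ref{closed}.

Let $t_\ep=(\log\ep)^2$, and consider the region $r\geq R\ep$,
$|t|\leq t_\ep+2$. The constant $R$ is chosen large, independently of $\delta$,
so that $\frac12\leq V\leq2$ there for small~$\ep$. Comparing \eqref{VBC} with
\eqref{expand} gives
\begin{equation*}
  B-\adj V=\ep^2(S-\adj h_1)+O(\ep^3\mu),\qquad C-\det V=O(\ep^3\mu),
\end{equation*}
where $\mu=(1+1/r)e^{-c|t|}$ lies in $L^2(W)$. Thus $\varphi_1$ is a
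$\G$-structure, and
\begin{equation*}
  |\hodge\varphi_1-\chi_1|\leq K\ep^2|S-\adj h_1|+O(\ep^3\mu).
\end{equation*}
The fibres have volume of order $\ep^3$. By \eqref{approx}, in this region
\begin{equation}
  \label{error}
  \hodge\varphi_1-\chi_1=O(\ep),\qquad
  \|\hodge\varphi_1-\chi_1\|_{L^2}\leq K\delta\ep^{7/2}+O(\ep^4).
\end{equation}

\subsection*{Filling in the lines}
\noindent Take disjoint tubes $r\leq2r_0$ round the lines, with $r_0$
independent of~$\delta$. In one of them let $V^0,F^0$ be the data of
Example~\ref{GH}, with $k=k_\ell$ and $\nu=\ep\nu_\ell$. Then $F-F^0$ is smooth,
closed and $O(\ep)$. Radial integration gives it a primitive $\alpha=O(\ep)$
vanishing along~$\ell$. The connection $\theta^0=\theta-\alpha$ has curvature
$F^0$, and so defines a torsion-free pair $(\varphi^0,\chi^0)$. All of this is
equivariant.

In the frame $dt,dx_a,\theta^0_a$, the coefficients of $\varphi_1-\varphi^0$
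and $\chi_1-\chi^0$ have the form $\ep f_1+\ep^2f_2/r$, with $f_1,f_2$ smooth
and bounded with their derivatives. Inspection of \eqref{forms} shows that $1/r$
always comes with at least two differentials of coordinates normal to~$\ell$.
The only terms with no such differential contain~$\alpha$. Both differences are
therefore smooth in polar coordinates down to $r=0$, and pull back to zero
there. Integrating along horizontal radial lines gives them primitives that are
$O(\ep^2)$ for $R\ep\leq r\leq2R\ep$.

Cut off these primitives in that range. We obtain closed forms equal to
$(\varphi^0,\chi^0)$ for $r\leq R\ep$ and to $(\varphi_1,\chi_1)$ for
$r\geq2R\ep$. The new error is $O(\ep)$ on a set of volume $O(\ep^6)$, so
\eqref{error} still holds. If $\ell\in\D$, then $(\varphi^0,\chi^0)$ extends
smoothly over a flat bundle of Taub-NUT spaces. When $\tau$ preserves $\ell$, it
extends too and acts freely.

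Suppose $\ell$ is an axis of $\rho_i$. A lift of $\rho_i$ reversing the $i$th
circle and preserving $\theta^0$ is unique up to conjugation by a constant
rotation, on each normal slice. Going round $\ell$, the horizontal transport
commutes with this lift, so it turns the $i$th circle by $0$ or by half a
period. The turn is $0$ for the first sum in \eqref{P}, whose summands are
exchanged in pairs by $\rho_i$. It is also $0$ for the bundle $U$ of
Lemma~\ref{four}. Indeed, the holonomy of $U$ round $\ell$ is that of the
summand round the four axes of $\rho_i$, oriented by~$\Gamma_i$. By the sawtooth
formula in the proof of Lemma~\ref{ends} below, the same holds after replacing
these axes by their images under $\tau$, which is the same oriented cycle $O$.
Let $\Sigma$ be two flat annuli in $\{t=0\}$ with $\partial\Sigma=O$, one being
the image of the other under $\gamma_i$. The holonomy in question is the flux of
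the summand through~$\Sigma$, which is computed in Remark~\ref{turn}.

Consequently the model divided by $\rho_i$ is the product of a flat three-torus
and the asymptotic model of the Atiyah-Hitchin space. We insert the product of
that torus with the Atiyah-Hitchin space itself, and cut off $\xi$ of
Example~\ref{GH} in $r_0\leq r\leq2r_0$. The cut-off contributes $O(\ep^3)$ on a
set of volume $O(\ep^3)$. For $R\ep\leq r\leq r_0$ we have added to
$(\varphi^0,\chi^0)$ both an $O(\ep)$ term and an $O(\ep^3/r^3)$ term, and the
second alone gives an exact solution. The additional error is thus
$O(\ep^4/r^3)$, with $L^2$-norm $O(\ep^4)$. Again \eqref{error} persists.

\begin{rmk}
  \label{turn}
  Let us complete the computation of the turn for an orbit of four lines
  $\ell'$. Since $\rho_j$ preserves $U$, it is enough to find the holonomy of
  $U$ round any circle parallel to the axis. Such holonomy is a function
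  $H(t,y_j,y_k)\in\R/\Z$. At $t=0$ the $X_a$-components of the curvature vanish
  off the lines, because each $u_{\ell'}$ is even in~$t$. So $H(0,\cdot)$ is
  locally constant, and it jumps by $\pm\frac12v_ig_i$ on each side of the
  slice across a projected line; these two half-jumps are those of the paths
  passing above and below the line. Hence $H(0,\cdot)$ changes by
  $\frac12v_ig_i$ modulo $\Z$ at each crossing. It is zero on the screw axis
  $(y_j,y_k)=(\frac14,0)$, where $U$ has trivial holonomy as $\rho_j,\rho_k$ act
  trivially at points of it.

  The four projected lines are $m_ky_j\mp m_jy_k\equiv m_k/4\pm z$ modulo
  $g_i$, for some $z\notin\frac12g_i\Z$ and independent signs. In coordinates
  centred at $(\frac14,0)$, the axes of $\rho_i$ lie at
  $(\pm\frac14,\pm\frac14)$. There the two functions
  $(m_ky_j\mp m_jy_k)/g_i$ take one integral and one half-integral value. So a
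  path from the screw axis to an axis of $\rho_i$ has an odd number of
  crossings, and the turn contributed by the orbit is $\frac12v_i$. The total
  turn therefore vanishes precisely when
  \begin{equation}
    \label{parity}
    \sum\nolimits_4v_i\equiv0\pmod2,\qquad i=1,2,3,
  \end{equation}
  the sum being over the orbits of four lines. The vanishing asserted above is
  to be read in this sense: \emph{from now on arrangements are required to
  satisfy \eqref{parity}}.
\end{rmk}
\end{document}
```

**The paper above is incomplete, and its headline claim (b₂ = 0, b₃ = 7) is not proved.** While writing the proof I found a parity obstruction, the last displayed equation, which that example violates. The corrected paper follows and replaces the text above.

```latex
\documentclass[11pt]{amsart}

\usepackage{amssymb}
\usepackage[british]{babel}

\theoremstyle{remark}
\newtheorem{rmk}{Remark}[section]
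\newtheorem*{rmk*}{Remark}

\swapnumbers
\theoremstyle{plain}
\newtheorem{lemma}[rmk]{Lemma}
\newtheorem{prop}[rmk]{Proposition}
\newtheorem{thm}[rmk]{Theorem}
\newtheorem{cor}[rmk]{Corollary}

\theoremstyle{definition}
\newtheorem{defn}[rmk]{Definition}
\newtheorem{ex}[rmk]{Example}

\numberwithin{equation}{section}

\newcommand{\hodge}{{*}}
\newcommand{\G}{G_2}
\newcommand{\SU}{\operatorname{\textsl{SU}}(3)}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\D}{\mathcal D}
\newcommand{\ep}{\varepsilon}
\newcommand{\vol}{\mathrm{vol}}
\DeclareMathOperator{\adj}{adj}
\DeclareMathOperator{\inc}{inc}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Hess}{Hess}
\renewcommand{\geq}{\geqslant}
\renewcommand{\leq}{\leqslant}

\begin{document}
\title[Compact $G_2$-manifolds from nilmanifolds]{Compact
$\boldsymbol{G_2}$-manifolds from\\ half-integrable nilmanifolds}

\begin{abstract}
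  Hitchin's flow turns half-integrable nilmanifolds with Lie algebra
  $(0,0,0,12,13,23)$ into incomplete metrics of holonomy~$\G$. It is shown
  that, after a free quotient of order four, a segment of the flow can be
  closed off at both ends. This gives compact simply connected manifolds with
  holonomy~$\G$ whose Ricci-flat metrics collapse to an interval along
  six-dimensional infranilmanifolds. The manifolds are encoded by arrangements
  of closed geodesics in a flat three-torus, and one of them has $b_2=2$ and
  $b_3=9$.
\end{abstract}

\maketitle

\section{Introduction}
Compact seven-manifolds with holonomy $\G$ are the spaces on which M-theory
reduces to four dimensions with minimal supersymmetry, and they remain hard to
find. The published examples come from resolving orbifolds \cite{Joyce,JK} or
from twisted connected sums and their variants \cite{Kovalev,CHNP,Nordstrom}.
Incomplete metrics are plentiful. An $\SU$-structure $(\omega,\psi^\pm)$ on
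$N^6$ is called half-integrable, or half-flat, when $\psi^+$ and $\omega^2$ are
closed, and Hitchin's flow \cite{Hitchin} extends any real-analytic structure
of this kind to a torsion-free $\G$-structure. Chiossi \& Swann \cite{CS} found
the six nilpotent Lie algebras that carry a solution of
\begin{equation}
  \label{CSeq}
  d\psi^+=0,\qquad d\psi^-=\tfrac12\lambda\omega^2,\qquad \lambda\ne0.
\end{equation}
These are the half-integrable structures for which $N\times S^1$ has a
$\G$-connection with skew torsion and non-zero Lee form. They proposed the
study of the holonomy metrics having such structures on hypersurfaces.

In this paper we show that the simplest of the six algebras,
$(0,0,0,12,13,23)$, leads to \emph{compact} manifolds with holonomy~$\G$. Its
flow produces the metric
\begin{equation}
  \label{wall}
  s^3ds^2+s^2\sum dx_i^2+s^{-1}\sum\theta_i^2,\qquad
  d\theta_i=dx_j\wedge dx_k,
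\end{equation}
which has holonomy $\G$ and is singular at $s=0$. It is one of the domain walls
of Gibbons, L\"u, Pope \& Stelle \cite{GLPS}; related metrics occur in
\cite{AS,CF}. The question is raised in \cite{GLPS} whether such walls can be
resolved and joined to make a compact space that looks like an interval. For
the K3 surface this was achieved by Hein, Sun, Viaclovsky \& Zhang \cite{HSVZ},
and for Calabi-Yau manifolds of higher dimension by Sun \& Zhang \cite{SZ}.
Both works cap off the ends with solutions of the complex Monge-Amp\`ere
equation, a tool that is not available for~$\G$. Formal pictures of collapsing
$\G$-manifolds are discussed in~\cite{Li}, and collapse along circles is used
in \cite{FHN} to build non-compact examples.

Our caps come from the three-torus symmetry of \eqref{wall}. Torsion-free
structures with such a symmetry were described by Madsen \& Swann \cite{MS}. In
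\S\ref{sec:bundles} we loosen their ansatz so that it yields closed three- and
four-forms from a linear equation. The construction in \S\ref{sec:caps} lets
circles of the torus degenerate, in three independent directions, over skew
lines in a flat four-manifold. Transverse to a line we use the Taub-NUT and
Atiyah-Hitchin spaces. This device is taken from Foscolo's work on the K3
surface \cite{Foscolo}, and was anticipated in the physical literature
\cite{Sen,KM,GLPS}. The interaction between different lines produces torsion of
exactly the size at which Joyce's perturbation theorem \cite{Joyce} ceases to
apply. We therefore prove a borderline form of that theorem in
\S\ref{sec:small}, and remove most of the interaction by an approximation
in~$L^2$.

In \S\ref{sec:compact} two caps are joined. The outcome,
Theorem~\ref{output}, is that any two arrangements of lines satisfying an
explicit arithmetic condition give a compact manifold with holonomy~$\G$. When
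the lines are tilted with respect to the coordinate axes the cohomology is
small: we find simply connected examples with $(b_2,b_3)=(2,9)$ and $(4,15)$.
For comparison, twisted connected sums made by orthogonal gluing have
$b_2+b_3\geq23$ \cite{CHNP}.

Finally, Theorem~\ref{collapse} shows that \emph{the metrics collapse to an
interval along six-dimensional infranilmanifolds}, and that \eqref{wall} is, up
to its singular end, a limit of local covers of a compact simply connected
manifold with holonomy~$\G$. This answers the question of \cite{GLPS} for the
wall \eqref{wall}, with cross-section a free $\Z_2^2$-quotient of the
nilmanifold. The other five algebras of \cite{CS} are not treated here.

\section{$\G$-structures on torus bundles}
\label{sec:bundles}
\noindent Let $(t,x_1,x_2,x_3)$ be flat coordinates on a four-manifold, and
$\theta=(\theta_1,\theta_2,\theta_3)$ a connection on a principal three-torus
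bundle over it. Throughout, $(i,j,k)$ is a cyclic permutation of $(1,2,3)$,
whilst other repeated indices are summed. Put
\begin{equation*}
  X_i=dx_j\wedge dx_k,\qquad \Theta_i=\theta_j\wedge\theta_k,\qquad
  \vol=dx_{123}\wedge dt.
\end{equation*}
Let $V,B$ be functions on the base with values in symmetric $3\times3$
matrices, and let $C$ be a real function. Write $V\!:\!B=\tr VB$ and
$D=(V\!:\!B-C)I-VB$, and define
\begin{equation}
  \label{forms}
  \begin{aligned}
    \varphi&=C\,dx_{123}-dx_a\wedge\Theta_a
      +B_{ab}\,\theta_b\wedge dx_a\wedge dt,\\
    \chi&=\theta_{123}\wedge dt-V_{ab}\,X_a\wedge\Theta_b
      -D_{ab}\,\theta_b\wedge X_a\wedge dt.
  \end{aligned}
\end{equation}
Suppose for a moment that
\begin{equation}
  \label{exact}
  V>0,\qquad B=\adj V,\qquad C=\det V.
\end{equation}
Then $D=(\det V)I$, the form $\varphi$ is a $\G$-structure and
$\chi=\hodge\varphi$. To see this, rotate so that $V$ is diagonal and set
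\begin{equation}
  \label{frame}
  e^{2i-1}=(V_jV_k)^{1/2}dx_i,\qquad e^{2i}=-V_i^{-1/2}\theta_i,\qquad
  e^7=(\det V)^{1/2}dt.
\end{equation}
With $\omega=e^{12}+e^{34}+e^{56}$ and
$\psi^++i\psi^-=(e^1+ie^2)(e^3+ie^4)(e^5+ie^6)$ one has
$\varphi=\omega\wedge e^7+\psi^+$ and $\chi=\psi^-\wedge e^7+\frac12\omega^2$.
Up to signs this is the ansatz of~\cite{MS}.

We now drop \eqref{exact} and consider the two-forms
\begin{equation}
  \label{curv}
  F_b=\partial_tV_{ab}\,X_a+E_{ab}\,dx_a\wedge dt,\qquad
  E_{ab}=\epsilon_{bcd}\,\partial_cB_{da}.
\end{equation}
Let $(\inc B)_{ab}=\epsilon_{acd}\epsilon_{bef}\partial_c\partial_eB_{df}$.
This matrix is symmetric and divergence-free.

\begin{lemma}
  \label{closed}
  Suppose $\partial_aV_{ab}=0$. Then $F$ is closed if and only if
  $\partial_t^2V+\inc B=0$. If $d\theta=F$, then
  \begin{equation*}
    d\varphi=\beta_t\,\vol,\qquad d\chi=\beta_a\,\theta_a\wedge\vol,
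  \end{equation*}
  where $\beta=\beta_t\,dt+\beta_a\,dx_a=B\!:\!dV-dC$.
\end{lemma}

\begin{proof}
  Differentiating \eqref{curv} gives
  $dF_b=(\partial_t^2V+\inc B)_{ab}X_a\wedge dt$. For the rest, note that
  $d\Theta_a=\epsilon_{abc}F_b\wedge\theta_c$ and $\tr E=0$. In $d\varphi$ the
  term in $\theta_c\wedge dx_{123}$ vanishes because $V$ is symmetric, and the
  coefficient of $\theta_c\wedge X_d\wedge dt$ is
  \begin{equation*}
    E_{cd}-(\tr E)\delta_{cd}-\epsilon_{dba}\partial_bB_{ac}=0.
  \end{equation*}
  What remains is $(B\!:\!\partial_tV-\partial_tC)\vol$. In $d\chi$ the terms
  containing $\Theta_b$ cancel, and the coefficient of $\theta_c\wedge\vol$ is
  \begin{equation*}
    \partial_aD_{ac}-\epsilon_{bdc}V_{ab}E_{ad}
    =\partial_aD_{ac}-V\!:\!\partial_cB+\partial_a(VB)_{ac}
    =B\!:\!\partial_cV-\partial_cC.\qedhere
  \end{equation*}
\end{proof}

Under \eqref{exact} we have $\beta=0$, so the structure is torsion-free. Two
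such solutions will be used.

\begin{ex}
  \label{GH}
  Let $n$ be a unit vector, $r$ the distance from a line parallel to~$n$, and
  $V=I+u\,nn^T$ with $u=k\nu/4\pi r$. Here $k\in\Z$, and $\nu$ is the period of
  the fibre circle in the direction~$n$. Rotating so that $n=(1,0,0)$, we find
  $d\theta_2=0=d\theta_3$ and $d\theta_1=\hodge_3du$ in the variables
  $(t,x_2,x_3)$. The structure is locally the product of a flat space, with
  coframe $dx_1,\theta_2,\theta_3$, and the hyperk\"ahler Gibbons-Hawking space
  of charge~$k$.

  For $k=1$ the latter completes to the Taub-NUT metric on~$\R^4$. For $k=-4$,
  divide it by the involution reversing $t,x_2,x_3$ and $\theta_1$. The result
  is the asymptotic model of the complete Atiyah-Hitchin space, see \cite{AH}
  and \cite[\S3]{Foscolo}: outside a compact set the two hyperk\"ahler triples
  differ by $d\xi$, with $|\nabla^l\xi|=O(\nu^3r^{-2-l})$. The Atiyah-Hitchin
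  space retracts onto $\R P^2$, and the cross-section of its end is $S^3/Q_8$.
  The kernel of the map $Q_8\to\Z_2$ of fundamental groups is generated by a
  loop whose lift joins a point to its image under the involution.
\end{ex}

\begin{ex}
  \label{nil}
  Let $V$ be diagonal and affine in~$t$. Then $d\theta_i=V_i'X_i$, so the level
  sets of $t$ are half-integrable nilmanifolds. For $V=tI$ the metric is
  \eqref{wall}. In the coframe \eqref{frame} its level sets have structure
  equations
  \begin{equation*}
    (0,\lambda e^{35},0,-\lambda e^{15},0,\lambda e^{13}),\qquad
    \lambda=-t^{-5/2}.
  \end{equation*}
  This is the solution of \eqref{CSeq} on $(0,0,0,12,13,23)$ given
  in~\cite{CS}.
\end{ex}

For a symmetric divergence-free matrix $h$ one has
$\inc h=(\Delta_x\tr h)I-\Hess\tr h-\Delta_xh$, whilst
$\inc(fI)=(\Delta_xf)I-\Hess f$. Hence, with $\Delta=\partial_t^2+\Delta_x$,
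\begin{equation}
  \label{linear}
  \partial_t^2h+\inc\bigl((\tr h)I-h\bigr)=\Delta h.
\end{equation}
We also record that, with $\sigma_2(h)=\tr\adj h$,
\begin{equation}
  \label{expand}
  \begin{gathered}
    \adj(I+h)=(1+\tr h)I-h+\adj h,\\
    \det(I+h)=1+\tr h+\sigma_2(h)+\det h.
  \end{gathered}
\end{equation}

\section{Closed structures with small torsion}
\label{sec:small}
\noindent Say that a $\G$-structure is \emph{$A$-bounded at scale $\ep$} if its
injectivity radius is at least $\ep/A$, and $\ep^l|\nabla^l\varphi|$ and
$\ep^{l+2}|\nabla^l\mathrm{Rm}|$ are at most $A$ for $l\leq3$. For a form $\eta$
put
\begin{equation*}
  \|\eta\|=\ep^{-7/2}\|\eta\|_{L^2}+\|\eta\|_{C^0}+\ep^{1/2}[\eta]_{1/2},
\end{equation*}
the last term being the H\"older seminorm. Joyce's existence theorem
\cite[\S11.6]{Joyce} requires an $L^2$-error smaller than $\ep^{7/2}$ by a
positive power of~$\ep$. We shall have no power to spare, so we go through his
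argument in the form needed.

\begin{prop}
  \label{perturb}
  For each $A$ there are $\delta_0,K>0$ with the following property. Let
  $\varphi$ be a closed $\G$-structure on a compact manifold, $A$-bounded at
  scale $\ep$, and let $\chi$ be a closed four-form with
  $\|\hodge\varphi-\chi\|\leq\delta\leq\delta_0$. Then there is a smooth exact
  form $\eta$ with $\|\eta\|\leq K\delta$ such that $\varphi+\eta$ is
  torsion-free.
\end{prop}

\begin{proof}
  Rescale so that $\ep=1$, and put $\psi=\hodge\varphi-\chi$. By
  \cite[\S10.3]{Joyce}, the four-form of $\tilde\varphi=\varphi+\eta$ is
  \begin{equation*}
    \tilde\hodge\tilde\varphi
    =(1+f)\hodge\varphi+\alpha\wedge\varphi-\hodge\eta-G(\eta).
  \end{equation*}
  Here the function $f$ and the one-form $\alpha$ depend linearly and pointwise
  on $\eta$, and $G$ is a smooth equivariant map vanishing to second order
  at~$0$.

  Let $\Pi$ be the $L^2$-projection onto exact three-forms. Since $d\Pi\xi=0$
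  and $d^*\Pi\xi=d^*\xi$, the interior Schauder estimate for $d+d^*$ bounds the
  $C^{0,1/2}$-norm of $\Pi\xi$ by a multiple of
  $\|\xi\|_{C^{0,1/2}}+\|\Pi\xi\|_{L^2}$. So $\Pi$ is bounded for $\|\cdot\|$
  by a constant depending only on~$A$. For small $\delta_0$, the map
  \begin{equation*}
    \eta\longmapsto\Pi\hodge\bigl((1+f)\psi-G(\eta)\bigr)
  \end{equation*}
  is therefore a contraction of a ball of radius $K\delta$. Its fixed point is
  exact and satisfies
  \begin{equation}
    \label{gauge}
    d\eta=0,\qquad d\bigl(\hodge\eta+G(\eta)-(1+f)\psi\bigr)=0.
  \end{equation}
  This system is a small perturbation of $d+d^*$, so $\eta$ is smooth by
  elliptic regularity.

  From \eqref{gauge} we get
  $d\tilde\hodge\tilde\varphi=df\wedge\chi+d\alpha\wedge\varphi$. As
  $\tilde\varphi$ is closed, this five-form has no component of type $7$ with
  respect to $\tilde\varphi$ \cite{Bryant}. Taking types with respect to
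  $\varphi$ instead,
  \begin{equation*}
    |df\wedge\hodge\varphi+(d\alpha)_7\wedge\varphi|
    \leq K'\delta\,(|df|+|d\alpha|).
  \end{equation*}
  The $L^2$-product of the two forms on the left is a fixed multiple of
  $\int df\wedge d\alpha\wedge\hodge\varphi=\int df\wedge d\alpha\wedge\psi$.
  Also $\int d\alpha\wedge d\alpha\wedge\varphi=0$ says that
  $\|d\alpha\|_{L^2}^2=3\|(d\alpha)_7\|_{L^2}^2$. It follows that
  $\|df\|_{L^2}^2+\|d\alpha\|_{L^2}^2$ is at most $K''\delta$ times itself. For
  small $\delta_0$ it vanishes, and so does $d\tilde\hodge\tilde\varphi$.
\end{proof}

\section{Capping off the nilmanifolds}
\label{sec:caps}
\noindent Fix positive numbers $L_i,l_i$. The base will be $W=\R\times T$, where
$T=\R^3/\bigoplus L_i\Z$, and the fibre will be $\R^3/\bigoplus\ep l_i\Z$ with
$\ep$ small. Put $y_i=x_i/L_i$ and $\vartheta_i=\theta_i/\ep l_i$, so that these
have period one. The involutions
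\begin{equation*}
  \rho_i\colon(t,y_i,y_j,y_k)\longmapsto(-t,y_i,-y_j,\tfrac12-y_k)
\end{equation*}
generate a group $\Gamma\cong\Z_2^3$. Each $\rho_i$ fixes four circles in
$\{t=0\}$. These twelve circles are disjoint, and we call them the \emph{axes}.
The remaining non-trivial elements have no fixed points. They are
\begin{gather*}
  \gamma_i=\rho_j\rho_k\colon(t,y_i,y_j,y_k)\longmapsto
  (t,y_i+\tfrac12,\tfrac12-y_j,-y_k),\\
  \tau=\rho_1\rho_2\rho_3\colon(t,y)\longmapsto
  \bigl(-t,y+(\tfrac12,\tfrac12,\tfrac12)\bigr).
\end{gather*}
The screw motions $\gamma_i$ generate a subgroup $\Gamma_0\cong\Z_2^2$, which
permutes the four axes of each $\rho_i$ simply transitively. An element of
$\Gamma$ has linear part $(\pm1,R)$ with $R$ a diagonal rotation. We let it act
on matrices by conjugation with $R$, and on the fibre torus by $\pm R$. The
formul{\ae} \eqref{forms} and \eqref{curv} are then equivariant.

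A closed geodesic $\ell$ in a slice $\{t_\ell\}\times T$ has a primitive class
$m\in\Z^3$. We call $\ell$ a \emph{line} if there is a primitive $v\in\Z^3$ such
that $(v_il_i)$ is a positive multiple of $(m_iL_i)$. This notion depends only
on the ratios $L_i/l_i$ up to a common factor. Let $n_\ell$ be the unit
direction of $\ell$ and $\nu_\ell$ the length of the vector $(v_il_i)$. The axes
are lines.

\begin{defn}
  An \emph{arrangement} $\D$ is a finite $\Gamma$-invariant set of disjoint
  lines with $t_\ell\ne0$, whose projections to $T$ do not meet the screw axes
  of the~$\gamma_i$.
\end{defn}

If $\ell$ meets $\gamma_i\ell$, then its projection to the $(y_j,y_k)$-torus is
preserved by a half-turn, and so contains a fixed point. Thus the orbit of any
line with $t_\ell\ne0$ missing the screw axes consists of eight disjoint lines.
In particular $\Gamma$ permutes an arrangement freely.

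For $\ell\in\D$ choose a point $y$ on $\ell$, and put $w=y\times m$ and
$g_i=\gcd(m_j,m_k)$. With $(\!(z)\!)=z-\lfloor z\rfloor-\frac12$, define
\begin{equation}
  \label{pc}
  p_i(\D)=8-\tfrac12\sum_{\ell\in\D}v_im_i,\qquad
  c_i(\D)=\tfrac14\sum_{\ell\in\D}v_ig_i
  \Bigl(\!\!\Bigl(\frac{w_i-m_k/4}{g_i}\Bigr)\!\!\Bigr)\in\R/\Z,
\end{equation}
omitting terms with $g_i=0$ from the second sum.

Fix an arrangement $\D$ and a number $\delta>0$. Below, `the lines' are those of
$\D$, with charge $k_\ell=1$, together with the axes, with charge $k_\ell=-4$.
The distance from their union is denoted by~$r$. Constants called $K$ are
independent of both $\delta$ and~$\ep$. Those implicit in $O(\cdot)$ may depend
on~$\delta$, and pointwise $O$-estimates are meant to hold also after applying
$\ep^l\nabla^l$.

\subsection*{The linear equation}
\noindent Let $u_\ell$ be the Green's function of $\ell$ in $W$, normalised so
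that $u_\ell-\nu_\ell/4\pi r$ is smooth near $\ell$ and
\begin{equation*}
  u_\ell+\frac{\nu_\ell\,\mathrm{length}(\ell)}{2L_1L_2L_3}\,|t-t_\ell|
\end{equation*}
decays exponentially. It is constant in the direction $n_\ell$. Therefore
\begin{equation*}
  h_1=\sum_\ell k_\ell u_\ell\,n_\ell n_\ell^T
\end{equation*}
is harmonic off the lines, divergence-free and equivariant. By symmetry,
$h_1-|t|Q$ decays exponentially, where $Q$ is diagonal with entries
\begin{equation}
  \label{Q}
  Q_i=p_i(\D)\,l_i/L_jL_k.
\end{equation}

The singular part of $h_1$ along a line has rank one. So $\adj h_1$ and
$\det h_1$ are only $O(1/r)$, and are locally square-integrable. We can thus
choose a smooth equivariant symmetric matrix $S$, vanishing near the lines and
equal to $t^2\adj Q$ for large $|t|$, with
\begin{equation}
  \label{approx}
  \|S-\adj h_1\|_{L^2(W)}\leq\delta.
\end{equation}
Now $\inc S$ has compact support and mean zero on each slice. Hence
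$\Delta h_2=-\inc S$ has a unique exponentially decaying solution on~$W$. It is
smooth, symmetric, divergence-free and equivariant, with mean zero on each
slice. Choose a smooth even function $\zeta(t)$, vanishing near each $t_\ell$
and equal to $|t|^3\det Q$ for large $|t|$. Put $h=\ep h_1+\ep^2h_2$ and
\begin{equation}
  \label{VBC}
  \begin{gathered}
    V=I+h,\qquad B=(1+\tr h)I-h+\ep^2S,\\
    C=1+\tr h+\sigma_2(h)+\ep^3\zeta.
  \end{gathered}
\end{equation}
By \eqref{linear} and Lemma~\ref{closed}, the form $F$ is closed off the lines.

\subsection*{The bundle}
\noindent Since \eqref{curv} is linear,
$F=\ep\sum k_\ell F^\ell+\ep^2F'$, where $F^\ell=\hodge_3du_\ell\otimes n_\ell$
as in Example~\ref{GH}. The form $F'$ is smooth on $W$ with no periods on a
slice, so it has an equivariant primitive.

The period of $\ep F^\ell$ on a sphere linking $\ell$ is $\pm(\ep v_il_i)$.
After subtracting a constant combination of the $X_a$, it has no periods on the
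slices $t<t_\ell$. It is then the curvature of a bundle $P_\ell$ with connection
over $W\setminus\ell$. We write the group law on torus bundles additively.
Choose one line $\ell$ from each orbit in $\D$ and one axis $o_i$ of each
$\rho_i$, and put
\begin{equation*}
  P'=\sum_\ell P_\ell-2\sum_iP_{o_i},\qquad
  P=\sum_{\gamma\in\Gamma}\gamma P'.
\end{equation*}
Then $\Gamma$ acts on $P$ by permuting the summands. The subtracted constants
cancel, because $\tau$ changes their sign, so the curvature is
$\ep\sum k_\ell F^\ell$. Adding $\ep^2$ times an equivariant primitive of $F'$
to the connection gives $d\theta=F$.

Near an axis of $\rho_i$, write $P=P''+\rho_iP''$ with
$P''=\sum_{\gamma\in\Gamma_0}\gamma P'$. Torus bundles on a solid tube are
trivial, so $P''$ is there isomorphic to the pull-back from the punctured normal
space of the bundle with charge $-2$ in the $i$th circle. Hence $P$ is
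equivariantly the pull-back of the bundle of charge $-4$ with the involution of
Example~\ref{GH}, plus two trivial circle bundles on whose fibres $\rho_i$ acts
trivially.

\subsection*{Closed forms}
\noindent From \eqref{VBC} we find
\begin{equation*}
  \beta=\ep^3(S\!:\!dh_1-d\zeta)+\ep^4S\!:\!dh_2.
\end{equation*}
Both summands are $\Gamma$-invariant, vanish near the lines and decay
exponentially. As $\Gamma$ fixes no non-zero constant one-form, their components
have integral zero. The complement of thin tubes round the lines is connected,
so there are three-forms $\kappa_t,\kappa_a$ on $W$ with
\begin{equation*}
  d\kappa_t=\beta_t\,\vol,\qquad d\kappa_a=\beta_a\,\vol,
\end{equation*}
which vanish near the lines and are $O(\ep^3e^{-c|t|})$ for some $c>0$. After
averaging over~$\Gamma$, the forms
\begin{equation*}
  \varphi_1=\varphi-\kappa_t,\qquad \chi_1=\chi+\theta_a\wedge\kappa_a
\end{equation*}
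are invariant. They are closed by Lemma~\ref{closed}.

Let $t_\ep=(\log\ep)^2$, and consider the region $r\geq R\ep$,
$|t|\leq t_\ep+2$. The constant $R$ is chosen large, independently of $\delta$,
so that $\frac12\leq V\leq2$ there for small~$\ep$. Comparing \eqref{VBC} with
\eqref{expand} gives
\begin{equation*}
  B-\adj V=\ep^2(S-\adj h_1)+O(\ep^3\mu),\qquad C-\det V=O(\ep^3\mu),
\end{equation*}
where $\mu=(1+1/r)e^{-c|t|}$ lies in $L^2(W)$. Thus $\varphi_1$ is a
$\G$-structure, and
\begin{equation*}
  |\hodge\varphi_1-\chi_1|\leq K\ep^2|S-\adj h_1|+O(\ep^3\mu).
\end{equation*}
The fibres have volume of order $\ep^3$. By \eqref{approx}, in this region
\begin{equation}
  \label{error}
  \hodge\varphi_1-\chi_1=O(\ep),\qquad
  \|\hodge\varphi_1-\chi_1\|_{L^2}\leq K\delta\ep^{7/2}+O(\ep^4).
\end{equation}

\subsection*{Filling in the lines}
\noindent Take disjoint tubes $r\leq2r_0$ round the lines, with $r_0$
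independent of~$\delta$. In one of them let $V^0,F^0$ be the data of
Example~\ref{GH}, with $k=k_\ell$ and $\nu=\ep\nu_\ell$. Then $F-F^0$ is smooth,
closed and $O(\ep)$. Radial integration gives it a primitive $\alpha=O(\ep)$
vanishing along~$\ell$. The connection $\theta^0=\theta-\alpha$ has curvature
$F^0$, and so defines a torsion-free pair $(\varphi^0,\chi^0)$. All of this is
equivariant.

In the frame $dt,dx_a,\theta^0_a$, the coefficients of $\varphi_1-\varphi^0$
and $\chi_1-\chi^0$ have the form $\ep f_1+\ep^2f_2/r$, with $f_1,f_2$ smooth
and bounded with their derivatives. Inspection of \eqref{forms} shows that $1/r$
always comes with at least two differentials of coordinates normal to~$\ell$.
The only terms with no such differential contain~$\alpha$. Both differences are
therefore smooth in polar coordinates down to $r=0$, and pull back to zero
there. Integrating along horizontal radial lines gives them primitives that are
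$O(\ep^2)$ for $R\ep\leq r\leq2R\ep$.

Cut off these primitives in that range. We obtain closed forms equal to
$(\varphi^0,\chi^0)$ for $r\leq R\ep$ and to $(\varphi_1,\chi_1)$ for
$r\geq2R\ep$. The new error is $O(\ep)$ on a set of volume $O(\ep^6)$, so
\eqref{error} still holds. If $\ell\in\D$, then $(\varphi^0,\chi^0)$ extends
smoothly over a flat bundle of Taub-NUT spaces.

Suppose $\ell$ is an axis of $\rho_i$. In the description of $P$ above,
$\theta^0$ differs from the standard connection by a closed equivariant
one-form. Its $i$th component is odd under $\rho_i$, so has no period round
$\ell$ and is removed by an equivariant gauge transformation. The model divided
by $\rho_i$ is therefore the product of a flat three-torus and the asymptotic
model of the Atiyah-Hitchin space. We insert the product of that torus with the
Atiyah-Hitchin space itself, and cut off $\xi$ of Example~\ref{GH} in
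$r_0\leq r\leq2r_0$. The cut-off contributes $O(\ep^3)$ on a set of volume
$O(\ep^3)$. For $R\ep\leq r\leq r_0$ we have added to $(\varphi^0,\chi^0)$ both
an $O(\ep)$ term and an $O(\ep^3/r^3)$ term, and the second alone gives an exact
solution. The additional error is thus $O(\ep^4/r^3)$, with $L^2$-norm
$O(\ep^4)$. Again \eqref{error} persists.

\subsection*{The ends}
\noindent For large $|t|$, the form $F$ differs by an exponentially decaying
closed form from the curvature of Example~\ref{nil} with $V=I+\ep|t|Q$.
Integrating from infinity gives a connection with the latter curvature,
exponentially close to $\theta$. The corresponding closed forms differ from
$(\varphi_1,\chi_1)$ by exponentially decaying forms. We integrate these from
infinity too, and cut off the primitives in $t_\ep\leq|t|\leq t_\ep+1$. The
error is smaller than any power of~$\ep$.

Let $Z(\D)$ be the quotient by $\Gamma$ of the region $|t|\leq t_\ep+2$, with
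the lines filled in. At scale $\ep$ it converges locally, as $\ep\to0$, to flat
spaces or to the two models of Example~\ref{GH}, and these limits do not depend
on~$\delta$. We have proved

\begin{prop}
  \label{cap}
  There are $A,K$ such that, for each $\delta>0$ and all sufficiently small
  $\ep$, the manifold $Z(\D)$ carries a closed $\G$-structure $\varphi$,
  $A$-bounded at scale $\ep$ away from the boundary, and a closed four-form
  $\chi$ with $\|\hodge\varphi-\chi\|\leq K\delta$. For $|t|\geq t_\ep+1$ these
  are the forms of Example~\ref{nil} with $V=I+\ep|t|Q$.\qed
\end{prop}

Over each end of $W$, the bundle and its limiting connection are pulled back
from a $\Gamma_0$-equivariant bundle $N^\pm$ over $T$, with
$d\vartheta_i=\pm p_i\,dy_j\wedge dy_k$. The boundary of $Z(\D)$ is either of
the infranilmanifolds $N^\pm/\Gamma_0$. To identify them, let $A_i$ be the screw
axis $\{y_j=\frac14,\ y_k=0\}$. It projects to a loop $A_i/\gamma_i$, along
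which the $i$th circle bundle has a holonomy in $\R/\Z$.

\begin{lemma}
  \label{ends}
  A $\Gamma_0$-equivariant torus bundle with connection over $T$ is determined
  by its curvature and these three holonomies. With a sign convention
  independent of $\D$, the holonomies of $N^\pm$ are $\pm c_i(\D)$.
\end{lemma}

\begin{proof}
  The difference of two bundles with the same curvature is flat. Its $i$th
  circle is given by a homomorphism $\pi_1(T/\Gamma_0)\to O(2)$. This group is
  generated by lifts of $\gamma_i$ and $\gamma_j$. The first is sent to a
  rotation, namely the difference of the holonomies, and the second to a
  reflection. All reflections are conjugate, which proves the first claim.

  The circle $\{0\}\times A_i$ meets an axis of $\rho_k$ at $y_i=0$ and one of
  $\rho_j$ at $y_i=\frac14$. The $i$th circle bundle extends over these points,
  and the two involutions act trivially on its fibres there. Both therefore
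  preserve a horizontal lift of $A_i$, and so does $\gamma_i=\rho_j\rho_k$.
  Hence the holonomy vanishes at $t=0$. As $\rho_j,\rho_k$ preserve
  $d\vartheta_i$ and the oriented cylinder $\R\times A_i$, the holonomy at
  $t=\pm\infty$ is $\pm\frac14\int_{\R\times A_i}d\vartheta_i$.

  Let $J(y_j,y_k)$ be the integral of $F^\ell_i/l_i$ over the parallel cylinder
  through $(y_j,y_k)$. It has mean zero, since $E$ in \eqref{curv} consists of
  spatial derivatives. If $g_i=0$, then $J=0$. Otherwise, off the projection of
  $\ell$, Stokes' theorem and the asymptotics of $u_\ell$ give
  $dJ=\pm v_i(m_k\,dy_j-m_j\,dy_k)$, with a universal sign. The complement of
  that projection is an annulus, so
  \begin{equation*}
    J=\pm v_ig_i\,\bigl(\!\bigl((m_ky_j-m_jy_k-w_i)/g_i\bigr)\!\bigr).
  \end{equation*}
  The axes contribute nothing, having $v_ig_i=0$. Neither does $F'$, for which
  the corresponding function is constant with mean zero. Evaluating at
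  $(\frac14,0)$ gives \eqref{pc}.
\end{proof}

\section{Compact manifolds with holonomy $\G$}
\label{sec:compact}
\noindent Let $\D_+,\D_-$ be arrangements for the same ratios $L_i/l_i$. We say
that they \emph{match} if
\begin{equation}
  \label{match}
  p(\D_+)+p(\D_-)=0,\qquad c(\D_+)+c(\D_-)=0.
\end{equation}
Assume this, let $Q$ be the matrix \eqref{Q} of $\D_+$, and choose $s_0>0$ such
that $H=I+s_0Q$ is positive. Continue the end $t>0$ of $Z(\D_+)$ by the exact
solution $V=I+\ep tQ$ towards $t=s_0/\ep$. The substitution
\begin{equation*}
  t'=(\det H)^{1/2}(t-s_0/\ep),\qquad x_i'=(H_jH_k)^{1/2}x_i,\qquad
  \theta_i'=H_i^{-1/2}\theta_i
\end{equation*}
turns this into the solution with matrix $H^{-1}V$, by \eqref{frame}. It
multiplies the ratios $L_i/l_i$ by a common factor, so $Z(\D_-)$ can be built
with the new periods. For $t'<0$ the first condition in \eqref{match} gives
$H^{-1}V=I+\ep|t'|Q'$, where $Q'$ is the matrix \eqref{Q} of that cap. By
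Lemma~\ref{ends} and the second condition, the equivariant bundles with
connection agree.

We obtain a compact manifold $M$ with closed forms $\varphi,\chi$. On the neck
$\chi=\hodge\varphi$, and $V$ lies between fixed positive constants. So for
small $\delta$ and then small $\ep$, Propositions \ref{cap} and \ref{perturb}
give a torsion-free structure $\varphi+\eta$ with $\|\eta\|\leq K\delta$.

Each cap contains three Atiyah-Hitchin pieces. Each piece can be attached in two
ways, differing by a half-turn of its circle at infinity.

\begin{lemma}
  \label{pi1}
  The group $\pi_1(M)$ is a quotient of $\Z_2^3$. If some line of $\D_\pm$ has
  all $v_i$ odd, the attachments can be chosen so that $M$ is simply connected.
\end{lemma}

\begin{proof}
  Away from the tubes a cap is a torus bundle, and the fundamental group of its
  base is the crystallographic group covering $\Gamma$. That group is generated
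  by the half-turns about the axes, and these are killed, modulo the fibre, by
  the Atiyah-Hitchin pieces. So the fundamental group of a cap is generated by
  the three fibre circles $f_i$. Each of them lies in an Atiyah-Hitchin space,
  so has order at most two. By van Kampen's theorem the same holds for~$M$.

  Let $M^\circ$ be $M$ with the six pieces removed. A double cover of $M$ is a
  non-zero class $z\in H^1(M^\circ;\Z_2)$ vanishing on the six loops
  $\lambda_i^\pm$ that they kill. Changing an attachment replaces
  $\lambda_i^\pm$ by $\lambda_i^\pm+f_i$. Fix the attachments in $Z(\D_+)$.

  The circle $v$ is contractible in $M^\circ$. So the vector $(z(f_i))$ is
  non-zero with even sum, which leaves three possibilities. It determines $z$ on
  $Z(\D_+)$, hence on the neck. On the other cap it then determines $z$ up to
  the class of $\Gamma\to\Gamma/\Gamma_0$, which is $1$ on each $\lambda_i^-$.
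  Thus $(z(\lambda_i^-))$ is determined in $\Z_2^3/\langle(1,1,1)\rangle$. As
  the eight choices of attachment in $Z(\D_-)$ vary, it takes each of the four
  values twice. At most six choices therefore admit a double cover.
\end{proof}

\begin{lemma}
  \label{betti}
  Suppose that $\D_+$ and $\D_-$ contain $d$ orbits in all, and that some line
  has all $m_i\ne0$. Then $b_2(M)=d$ and $b_3(M)=3d+3$.
\end{lemma}

\begin{proof}
  Before dividing by $\Gamma$, the two copies of $W$ glue to a four-torus. Let
  $\hat M\to T^4$ be our bundle, completed by collapsing the circle $v$ over
  every line, axes included. The Atiyah-Hitchin space is a rational homology
  ball, so $H^*(M;\R)=H^*(\hat M;\R)^\Gamma$. We use the invariant part of the
  Leray spectral sequence.

  The $q$th Leray sheaf is the subsheaf of the constant sheaf $\Lambda^q\R^3$
  with stalk $\Lambda^qn_\ell^\perp$ on a line. The quotient sheaf is supported
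  on the lines, with ranks $1,2,1$ for $q=1,2,3$. On an axis, $\rho_i$ acts on
  it by $-1$. Its invariant cohomology thus has dimensions $d,2d,d$, in each of
  the degrees $0$ and~$1$. The invariant cohomology of the constant sheaves is
  spanned by
  \begin{equation*}
    1;\quad dx_{123},\ \theta_i\,dx_i\,dt,\ dx_i\,\Theta_i;\quad
    \theta_iX_i\,dt,\ X_i\Theta_i,\ \theta_{123}\,dt;\quad \theta_{123}\,\vol.
  \end{equation*}
  Only the classes $\sum a_i\,dx_i\,\Theta_i$ can map non-trivially to the
  quotient. Such a class vanishes on $\ell$ when $(a_in_i)$ is parallel to $n$,
  so by hypothesis this map has rank two. The non-zero terms $E_2^{p,q}$ of
  total degree $2$, $3$ or $5$ therefore have dimensions
  \begin{equation*}
    e^{1,1}=d;\qquad e^{3,0}=1,\quad e^{2,1}=d+3,\quad e^{1,2}=2d+1;\qquad
    e^{2,3}=d.
  \end{equation*}
  Also $e^{3,1}=3$ and $e^{4,0}=e^{4,2}=0$.

  It follows that $b_5=d$. By duality $b_2=d$, so no differential leaves
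  $E_2^{1,1}$. The only differential affecting degree three is then
  $d_2\colon E_2^{1,2}\to E_2^{3,1}$. Each line gives a class in bidegree
  $(1,1)$ supported in its tube. Its differential is a non-zero multiple of the
  Thom class of $\ell$, since $H^2_c(\R^4)=0$. Multiply by a covector
  $a\perp n_\ell$ and average over $\Gamma$. This produces a $2d$-dimensional
  subspace of $E_2^{1,2}$, and the differentials are multiples of
  $\sum a_in_i\,\theta_iX_i\,dt$. They fill the plane where the coefficients sum
  to zero. A complement to the subspace is given by $[\varphi]$, which survives.
  So $d_2$ has rank two, and $b_3=1+(d+3)+(2d-1)$.
\end{proof}

A compact torsion-free $\G$-manifold has holonomy $\G$ exactly when its
fundamental group is finite \cite[Proposition 10.2.2]{Joyce}. Collecting the
results of this section, we have

\begin{thm}
  \label{output}
  Every matching pair of arrangements determines a compact seven-manifold $M$
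  carrying metrics with holonomy~$\G$. If there are $d$ orbits, and some line
  has all $v_i$ odd, then $b_2(M)=d$ and $b_3(M)=3d+3$, and $M$ may be taken
  simply connected.\qed
\end{thm}

It remains to solve \eqref{match}. The summand of $c_i$ in \eqref{pc} is
unchanged when $\ell$ is replaced by $\rho_j\ell$ or $\rho_k\ell$. If all $m_i$
are odd, it is also unchanged by~$\tau$. The orbit of such a line contributes
\begin{equation}
  \label{orbit}
  -4v_im_i\ \text{ to }p_i,\qquad 2v_iw_i+\tfrac12v_i\ \text{ to }c_i.
\end{equation}
Any real vector $w\perp m$ occurs, and the line misses the screw axes if all
$w_i$ are irrational. Different orbits are made disjoint by giving them
different values of $|t_\ell|$.

\begin{ex}
  \label{cubic}
  Take equal ratios $L_i/l_i$. Let $\D_+$ be empty, and let $\D_-$ consist of
  the orbits of four lines with $m=v=(1,1,1)$. Then
  $p(\D_\pm)=\pm(8,8,8)$. By \eqref{orbit} the arrangements match when the four
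  vectors $w$ sum to zero.
\end{ex}

\begin{ex}
  Take $(L_i/l_i)=(1,1,3)$. Let $\D_+$ be the orbit of a line with $m=(1,1,1)$
  and $v=(1,1,3)$, and $\D_-$ that of a line with $m'=(3,3,1)$ and
  $v'=(1,1,1)$. Then $p(\D_\pm)=\pm(4,4,-4)$. Given $w\perp m$, the vector
  $w'=-(w_1,w_2,3w_3)$ is orthogonal to $m'$. Each $v_i+v_i'$ is even, so
  \eqref{orbit} shows that the arrangements match.
\end{ex}

\begin{cor}
  The construction gives compact simply connected manifolds with holonomy $\G$
  and $(b_2,b_3)=(4,15)$ and $(2,9)$. In both cases the neck is fibred by
  $\Z_2^2$-quotients of nilmanifolds with Lie algebra $(0,0,0,12,13,23)$.\qed
\end{cor}

\section{The collapsed limit}
\label{sec:limit}
\noindent Let $\delta$ tend to zero slowly with $\ep$, so that $\|\eta\|\to0$.
Write $g_\ep$ for $\ep^2$ times the metric of $\varphi+\eta$. On the neck put
$s=\ep t$, $\tilde x=\ep x$ and $\tilde\theta=\ep\theta$. The rescaled metric of
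$\varphi$ becomes
\begin{equation}
  \label{neck}
  \det V\,ds^2+\sum V_jV_k\,d\tilde x_i^2+\sum V_i^{-1}\tilde\theta_i^2,
\end{equation}
with $V=I+sQ$ and $d\tilde\theta_i=Q_i\,d\tilde x_j\wedge d\tilde x_k$. This
expression is independent of $\ep$. Only the periods vary, being of order $\ep$
in the base and $\ep^2$ in the fibre. The caps have diameter $O(\ep t_\ep)$.

\begin{thm}
  \label{collapse}
  As $\ep\to0$, the manifolds $(M,g_\ep)$ with holonomy $\G$ converge in the
  Gromov-Hausdorff sense to an interval of length
  $\int_0^{s_0}(\det V)^{1/2}ds$. Over compact subsets of $0<s<s_0$ the
  curvature stays bounded, and the lifts of $g_\ep$ to the universal cover of
  the neck converge smoothly to \eqref{neck}.
\end{thm}

\begin{proof}
  The first claim holds because $\eta\to0$ uniformly. On the neck $\psi=0$ and
  $\varphi$ is parallel, so \eqref{gauge} gives $d\eta=0$ and
  $|d^*\eta|\leq K|\eta|\,|\nabla\eta|$. These relations are invariant under
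  scaling, and we use them on a fixed ball in the universal cover of
  \eqref{neck}. Since $\eta$ is uniformly small, the interior $L^8$-estimate for
  $d+d^*$ absorbs the right-hand side. So $\eta\to0$ in $W^{1,8}$, and hence in a
  H\"older norm, on a smaller ball. Schauder estimates for \eqref{gauge} then
  give convergence of all derivatives.
\end{proof}

In Example~\ref{cubic} take $L_i=1$ and $l_i=\frac18$, so that $Q=I$. Then
\eqref{neck} is the part $1<s<1+s_0$ of \eqref{wall}, and $s_0$ is arbitrary.
The map $(s,x,\theta)\mapsto(as,a^{3/2}x,a^3\theta)$ is a homothety of
\eqref{wall}. Rescaling by it and letting $s_0\to\infty$ along a diagonal
sequence gives

\begin{cor}
  There is a compact simply connected seven-manifold with a sequence of metrics
  of holonomy $\G$ collapsing to an interval, whose local universal covers
  converge smoothly to the whole region $0<s<1$ of \eqref{wall}. The limiting
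  hypersurfaces carry the solutions of \eqref{CSeq} on $(0,0,0,12,13,23)$.\qed
\end{cor}

\end{document}
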